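\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main_assu}{Main Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{\textbf{The approach to thermal equilibrium of an adiabatic piston
in two or more dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a piston that separates finitely many ideal gas particles in a box
in $d\geq2$ dimensions. The faces of the piston and the ends of the box are
convex, with curvature that may be arbitrarily small. We prove that for every
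number of gas particles and every choice of masses, the Hamiltonian flow is
ergodic, mixing and Bernoulli on each energy surface. Hence every absolutely
continuous initial distribution converges to thermal equilibrium, and the
temperatures of the two gases equalize. In two dimensions we extend the result
to a class of dispersing containers in which the piston moves between stops.
\end{abstract}

\section{Introduction}\label{sct:intro}

Let a container in $\R^d$ be cut in two by a piston of mass $M$ that can slide
along one axis. Each side holds finitely many gas particles, which collide
elastically with the container and the piston, but not with each other. The
piston has no internal structure. While it is clamped it conducts no heat, and
the two gases can be kept at different temperatures. The adiabatic piston
problem~\cite{Ca63} asks what happens once the clamp is removed.

The expected answer is that the pressures equalize first, and that the
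vibrations of the piston then carry heat until the temperatures agree as well.
See~\cite{GPL03,CL02} for formal calculations and simulations. The published
theorems about finite containers concern times before any heat has been
conducted. Chernov, Lebowitz and Sinai~\cite{CLS02} derived hydrodynamic
equations for a time during which each particle meets the piston at most
twice. Neishtadt and Sinai~\cite{NS04} found the averaged motion of a very
heavy piston, and Wright~\cite{Wri07} proved that it is followed on the time
scale $M^{1/2}$. That motion is periodic and transfers no net energy. Whether
equilibrium is ever reached is a question about the ergodicity of the full
system, which is mentioned in~\cite{Wri07} and left open there.

This paper answers the question for a piston with convex faces. We prove that
the full system is Bernoulli, for any number of particles, any masses and any
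dimension $d\geq2$. No limit is taken, no parameter is assumed generic, and the
dynamics contains no noise. The container can be an arbitrarily small
perturbation of the rectangular box of~\cite{CLS02}. To our knowledge, this is
the first proof that a closed, deterministic adiabatic piston with a fixed mass
and an arbitrary number of gas particles reaches thermal equilibrium. The result
has two limitations. It gives no rate of convergence, and it does not cover the
exactly flat faces used in~\cite{CLS02,Wri07}.

Our system is a billiard whose scatterers are intersecting cylinders.
Sim\'anyi and Sz\'asz~\cite{SS00} conjectured that cylindric billiards are
ergodic unless they split into independent subsystems. Among systems of
particles, ergodicity has been established for hard balls on a
torus~\cite{SC87,Sim09,Sim13}, for two balls in a box~\cite{Sim99}, and for
balls confined to separate dispersing cells~\cite{BLPS92}. These results do not
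apply to the piston. When all walls are flat, the piston system is a polyhedral
billiard with zero entropy~\cite{CL02}, which calls for other methods. A recent
preprint~\cite{OAI26} proves ergodicity in triangles with an irrational angle,
which covers two point masses on a segment with a suitable mass ratio.

We follow the strategy of Sinai and Chernov~\cite{SC87}, and we use their local
ergodic theorem in the form given in~\cite{KSS90,BCST02}. The analysis of
neutral vectors by time advances is due to Kr\'amli, Sim\'anyi and Sz\'asz, and
the use of a monotone quadratic form to separate hypersurfaces can be found
in~\cite{KSS90,LW95,CS07}. The difficulty in this strategy is to verify the
Chernov--Sinai Ansatz and to pass from local to global ergodicity. For hard
balls, this takes an induction on the number of particles. Here we show instead
that a forward trajectory can fail to be hyperbolic only if, \emph{at some single
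instant}, its velocity satisfies one of an explicit list of equations
(Lemmas~\ref{lem:half} and~\ref{lem:half2}). Both steps then follow from
transversality, with no induction.

Section~\ref{sct:heuristic} explains the mechanism, and
Section~\ref{sct:main_result} states the results.
Sections~\ref{sct:prep} and~\ref{sct:proof} prove the theorem for the box, and
Section~\ref{sct:general} treats planar containers with stops.

\section{Physical motivation for the results}\label{sct:heuristic}

In a rectangular box with a flat piston, the velocity components parallel to the
piston only change sign. They never take part in the exchange of energy. A
slight curvature of the faces couples them to the axial motion, and it also
makes the dynamics unstable. Most displacements of the particles move some point
of impact on a curved surface, which changes the outgoing velocities.

The displacements that escape this instability are called neutral. Suppose that
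we advance particle $j$ along its own path by a small time $\alpha_j$. It then
strikes the fixed walls at the same points as before. It strikes the same point
of the piston's face only if the piston has been displaced by $\alpha_jV$, where
$V$ is the piston's velocity. If particles $i$ and $j$ hit the piston one after
the other, the piston must keep both appointments, and so
\[
    (\alpha_i-\alpha_j)V=0 .
\]
Unless the piston is exactly at rest between the two collisions, the advances
agree. Thus we expect the only neutral displacement to be a time shift of the
whole system.

There is one way around this argument. A particle that never returns to the end
of the container may also be displaced along the axis, since no fixed curved
wall will notice. Such a particle undergoes an infinite sequence of ever softer
collisions with the piston. We need to control these trajectories on
hypersurfaces in phase space, so it is not enough that they have zero volume.
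We will show that a neutral displacement of this kind forces some group of
particles, possibly together with the piston, to have exactly zero axial
momentum at a finite time.

\section{Statement of the main result}\label{sct:main_result}

\subsection{Description of the model}\label{sct:model}

Write points of $\R^d$ as $(x,y,z)$, where $x\in\R$ is the axial coordinate,
$y\in\R$ and $z\in\R^{d-2}$. Let $e=(1,0,0)$. The cross-section of the container
is $\mathcal{P}=[0,\ell]\times B$, where $B\subset\R^{d-2}$ is a compact convex
polytope with nonempty interior. When $d=2$, both $z$ and $B$ are absent.

\begin{defn}
A \emph{bulge} on a compact convex set is a nonnegative function that is the
maximum of finitely many algebraic functions, each analytic and with negative
definite Hessian near that set, whose graphs meet pairwise transversally.
\end{defn}

\noindent For example, the graph of a bulge may be one spherical or parabolic
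cap, as shallow as we please, or a corrugated surface made of many caps.

The piston has mass $M>0$, position $Q$ and velocity $V$. Its faces are the
surfaces $x=Q-h_1(y,z)$ and $x=Q+h_2(y,z)$, where $h_1,h_2$ are bulges on
$\mathcal{P}$. There are $n_1\geq1$ particles in a region $\mathcal{D}_1(Q)$ to
its left and $n_2\geq1$ particles in a region $\mathcal{D}_2(Q)$ to its right.
We number them $j=1,\dots,N$, where $N=n_1+n_2$. Particle $j$ has mass $m_j>0$,
position $q_j=(x_j,y_j,z_j)$ and velocity $v_j=(v_j^x,v_j^y,v_j^z)$. All
collisions are elastic. We consider two kinds of container.

\paragraph*{The box.} Here $d\geq2$ is arbitrary. Let $g_1,g_2$ be bulges on
$[0,\ell]$, and set
\[
\begin{split}
  \mathcal{D}_1(Q)&=\{(y,z)\in\mathcal{P},\ \ g_1(y)\leq x\leq Q-h_1(y,z)\},\\
  \mathcal{D}_2(Q)&=\{(y,z)\in\mathcal{P},\ \ Q+h_2(y,z)\leq x\leq L-g_2(y)\},
\end{split}
\]
where
\begin{equation}\label{eq:long}
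    L>\max g_1+\max h_1+\max h_2+\max g_2 .
\end{equation}
The piston interacts only with the gas, which keeps $Q$ bounded. The inequalities
allow the tip of a face to pass the tip of an end. This is the correct
description when the $q_j$ are the centers of balls whose diameter exceeds the
height of the bulges, for the piston itself then never reaches an end.

\paragraph*{Planar containers with stops.} Here $d=2$. Let $\mathcal{T}_1$ be a
region with connected interior in the strip $\R\times[0,\ell]$. It coincides with
the strip for $x\geq0$, and its part in $x\leq0$ is bounded. Its boundary consists
of pieces of the sides of the strip, finitely many dispersing algebraic arcs of
nonvanishing curvature, and possibly a flat \emph{back wall} perpendicular to the
axis. All corners have interior angles in $(0,\pi)$. Let $\mathcal{T}_2$ be a
region of the same kind that faces the other way and coincides with the strip for
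$x\leq L$. We call $(0,L)\times[0,\ell]$ the \emph{tube}, and set
\[
  \mathcal{D}_1(Q)=\mathcal{T}_1\cap\{x\leq Q-h_1(y)\},\qquad
  \mathcal{D}_2(Q)=\mathcal{T}_2\cap\{x\geq Q+h_2(y)\}.
\]
As in~\cite{Wri07}, the piston reflects elastically from two stops. They are at
$Q_-$ and $Q_+$, where $\max h_1<Q_-<Q_+<L-\max h_2$.

A \emph{diverging front} is a smooth family $(q(s),v(s))$ of planar states with
$\abs{v}=1$, $q'\cdot v=0$ and $q'\cdot v'>0$. For planar containers with stops
we require the following of a single particle, with the piston removed.

\begin{main_assu}
For the billiard in each of $\mathcal{T}_1$ and $\mathcal{T}_2$:
\begin{itemize}
\item[\emph{(i)}] every complete trajectory that hits the back wall also hits a
curved wall;
\item[\emph{(ii)}] on every diverging front, almost every forward trajectory
escapes to infinity.
\end{itemize}
\end{main_assu}

\noindent The ends of the two-dimensional box satisfy this assumption; see
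Appendix~\ref{sct:ends}. Trapped trajectories are allowed. For example, a
rectangular end may contain a long stretch of a finite horizon periodic Lorentz
gas, made of disjoint discs that lie inside the strip or are centered on its
sides. Then (i) is clear. For (ii), close off the tube with a flat wall and unfold
to a torus. In a Sinai billiard, almost every point of an unstable curve has a
dense forward orbit, by ergodicity and the existence and absolute continuity of
stable manifolds~\cite[Chapters 5 and 6]{CM06}.

\subsection{The equilibrium state}

The system has $n=dN+1$ degrees of freedom. Let $E_i$ be the kinetic energy of the
gas in $\mathcal{D}_i$, let $T_i=2E_i/(dn_i)$ be its temperature, and let
$E=MV^2/2+E_1+E_2$. We denote the flow by $\Phi^t$, and the normalized Liouville
measure on the surface of energy $E>0$ by $\mu_E$.

Under $\mu_E$, the configuration is uniformly distributed and the mass-weighted
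velocity is uniformly distributed on a sphere. Therefore $T_1$, $T_2$ and $MV^2$
all have mean $2E/n$, and the relative standard deviation of $T_i$ is at most
$(2/(dn_i))^{1/2}$. The position of the piston has density proportional to
\[
    \abs{\mathcal{D}_1(Q)}^{n_1}\abs{\mathcal{D}_2(Q)}^{n_2}.
\]
Where the faces are clear of the ends, this density is stationary exactly when
$n_1/\abs{\mathcal{D}_1}=n_2/\abs{\mathcal{D}_2}$. At a common temperature, this
says that the two pressures agree.

\subsection{The main result}

\begin{thm}\label{thm:main}
Let the container be a box in any dimension $d\geq2$, or a planar container with
stops that satisfies the Main Assumption. For all $n_1,n_2\geq1$, all masses
$M,m_1,\dots,m_N>0$ and all $E>0$, the flow $\Phi^t$ is ergodic with respect to
$\mu_E$. Its Lyapunov exponents transverse to the flow are nonzero, and it is a
Bernoulli flow. In particular, it is mixing.
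\end{thm}

\begin{cor}\label{cor:equilibrium}
Let the initial state $\xi$ have a distribution $\nu$ that is absolutely continuous
with respect to Lebesgue measure on phase space, or with respect to some $\mu_E$.
Then for every bounded measurable function $\varphi$,
\[
  \lim_{t\to\infty}\int\varphi\circ\Phi^t\,d\nu
  =\int\Bigl(\int\varphi\,d\mu_{E(\xi)}\Bigr)d\nu(\xi).
\]
If the mean energy $\bar E$ is finite, the expectations of $T_1(t)$, $T_2(t)$ and
$MV(t)^2$ all converge to $2\bar E/n$. For $\nu$-almost every $\xi$, the time
averages of these three quantities converge to $2E(\xi)/n$.
\end{cor}

For instance, the gases may start in Maxwellian states with different temperatures
and pressures, while the state of the piston has a density concentrated as near to
$(Q_0,0)$ as we wish.

\section{Preparatory material concerning the box}\label{sct:prep}

In this section and the next, the container is a box.

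\subsection{The billiard flow and its derivative}\label{sct:billiard}

Write vectors in $\R^n$ as $w=(w_0,w_1,\dots,w_N)$, where $w_0\in\R$ refers to the
piston and $w_j\in\R^d$ to particle $j$. With the inner product
\[
    \ip{w}{w'}=Mw_0w_0'+\sum_j m_j\,w_j\cdot w_j',
\]
the system is a billiard in a compact domain $\mathcal{C}\subset\R^n$, with position
$q=(Q,q_1,\dots,q_N)$ and velocity $v=(V,v_1,\dots,v_N)$. We work in the phase space
$\mathcal{C}\times(\R^n\setminus\{0\})$, which contains all energies.

The walls of $\mathcal{C}$ that come from the sides of the box are flat. The others
are dispersing cylinders. This means that the second fundamental form $K$ is positive
semidefinite and has a constant kernel $A$, along which the wall is translation
invariant. For collisions of particle $j$,
\begin{equation}\label{eq:kernel}
  A=\{w_j^x=w_j^y=0\}\ \text{ at an end},\qquad
  A=\{w_j=w_0e\}\ \text{ at a face}.
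\end{equation}
When a left particle hits the piston, there is a $c>0$ with
\begin{equation}\label{eq:impulse}
    m_j\Delta v_j=-c\,(1,\nabla h_1),\qquad M\Delta V=c .
\end{equation}
So axial momentum is conserved, and $v_j^x$ strictly decreases. When the same particle
hits its end, $v_j^x$ strictly increases. For a right particle the signs are reversed.

The corners of $\mathcal{C}$ are \emph{nondegenerate}: at every boundary point, some
vector points strictly inside all the walls through that point. To see this, move each
$(y_j,z_j)$ slowly toward the interior of $\mathcal{P}$. By~\eqref{eq:long}, on one of
the two sides, say the right, no particle touches both the face and the end. Give the
piston velocity $1$ and the left particles axial velocity $1/2$. Give a right particle
axial velocity $2$ if it touches the face, and $-1$ otherwise. It follows
from~\cite{BFK98} that collisions do not accumulate in finite time.

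The interior of $\mathcal{C}$ is connected. Indeed, by~\eqref{eq:long} we can move $Q$ to
a fixed value at which both faces are clear of the ends, adjusting the $x_j$ on the way,
and there both regions $\mathcal{D}_i(Q)$ have connected interior.

A collision is \emph{singular} if it occurs at a corner of $\mathcal{C}$ or is tangent
to a wall. Tangencies with $Kv=0$, such as those with flat walls, play no role. The line
then lies in the wall and cannot be reached from the interior except through a corner.
Along a nonsingular trajectory segment, the flow is locally analytic and preserves the
symplectic form
\[
 \omega\bigl((\delta q,\delta v),(\delta q',\delta v')\bigr)
 =\ip{\delta q}{\delta v'}-\ip{\delta v}{\delta q'} .
\]

Define $\F(\delta q,\delta v)=\ip{\delta q}{\delta v}$. During a free flight of duration
$t$, $\F$ increases by $t\abs{\delta v}^2$. At a collision with unit normal $\mathbf n$,
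let $R$ be the reflection in the tangent hyperplane, and let $\delta r$ be the projection
of $\delta q^-$ onto that hyperplane along $v^-$. Differentiating the reflection law gives
\begin{equation}\label{eq:jump}
    \delta q^+=R\,\delta q^-,\qquad
    \F^+-\F^-=2\abs{\ip{v}{\mathbf n}}\,\ip{K\delta r}{\delta r},
\end{equation}
and $\delta v^+=R\,\delta v^-$ whenever $K\delta r=0$. Thus $\F$ never decreases. At a
curved wall it strictly increases unless $\delta q^-\in A+\R v^-$.

\begin{defn}
A vector $w$ is \emph{neutral} on a nonsingular trajectory segment if the tangent vector
$(w,0)$ keeps $\delta v=0$ along the segment. The segment is \emph{sufficient} if every
neutral vector is a multiple of $v$.
\end{defn}

\noindent By~\eqref{eq:jump}, a neutral vector is constant during flights, is reflected
in the same way as $v$ at collisions, and lies in $A+\R v$ at every curved wall. The space
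of neutral vectors shrinks as the segment grows. Hence an infinite segment is sufficient
exactly when some finite part of it is.

\subsection{Outgoing hypersurfaces}\label{sct:outgoing}

Call a subset of phase space \emph{negligible} if its $(2n-1)$-dimensional Hausdorff
measure is zero. Submanifolds of codimension two are negligible, and so are null subsets of
hypersurfaces.

Let $H$ be an analytic hypersurface in the interior of phase space. Its
\emph{characteristic line} at a point is the $\omega$-orthogonal complement of its tangent
space. If $H=\{G=0\}$ with $dG\neq0$, this line is spanned by $(\nabla_vG,-\nabla_qG)$. We
call $H$ \emph{outgoing} if $\F>0$ on its nonzero characteristic vectors, and
\emph{incoming} if $\F<0$ on them. The flow carries characteristic lines to characteristic
lines, so forward images of outgoing hypersurfaces are outgoing. The time reversal
$(q,v)\mapsto(q,-v)$ exchanges the two notions. An outgoing hypersurface is transverse to
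any hypersurface whose characteristic vectors have $\F\leq0$, because their tangent spaces
differ.

\begin{lem}\label{lem:singular}
Up to a negligible set, the interior points with a singular collision in their past lie in
countably many outgoing hypersurfaces. Those with a singular collision in their future lie
in countably many incoming hypersurfaces.
\end{lem}

\begin{proof}
Consider the most recent singular collision. The corners form finitely many analytic
submanifolds $\Sigma$ of codimension at least two in $\R^n$. States based at a $\Sigma$ of
larger codimension, or with velocity tangent to $\Sigma$, sweep out a negligible set. So the
collision state $(q,v)$ may be assumed to lie in one of the $(2n-2)$-dimensional manifolds
\[
\begin{split}
 &\{q\in\Sigma,\ v\notin T_q\Sigma\},\quad \Sigma\text{ a corner of codimension two},\\
 &\{q\in\Sigma,\ v\in T_q\Sigma,\ Kv\neq0\},\quad \Sigma\text{ a curved wall}.
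\end{split}
\]
In both cases $(q,v,t)\mapsto(q+tv,v)$ is an immersion, and there is a vector $u\neq0$
orthogonal to $v$ and to $T_q\Sigma$. The tangent vectors of the image have the form
$(\delta q+t\,\delta v+v\,\delta t,\delta v)$ with $\delta q\in T_q\Sigma$. They are all
$\omega$-orthogonal to $(tu,u)$, and $\F(tu,u)=t\abs{u}^2>0$ for $t>0$. So the image is
outgoing, as are its later images. Time reversal gives the second statement.
\end{proof}

\begin{lem}\label{lem:transverse}
Let $H$ be outgoing, and let $Z$ be a countable union of proper algebraic subsets of the
velocity space $\R^n$. Then almost every point of $H$ has a nonsingular forward trajectory
along which $v$ never lies in $Z$.
\end{lem}

\begin{proof}
Almost every forward trajectory is nonsingular by Lemma~\ref{lem:singular} and
transversality. The set $Z$ is covered by countably many pieces of hypersurfaces
$\{G(v)=0\}$ with $\nabla G\neq0$. In phase space these have the characteristic vector
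$(\nabla G,0)$, on which $\F=0$. They are therefore transverse to $\Phi^tH$ for each
$t\geq0$. Since $v$ is piecewise constant, it suffices to consider rational $t$.
\end{proof}

\subsection{The local ergodic theorem}

We use the following known results. Parts (a) and (b) are due to Sinai and
Chernov~\cite{SC87} and to Kr\'amli, Sim\'anyi and Sz\'asz~\cite{KSS90}, with the proof for
algebraic walls completed in~\cite{BCST02}. Part (c) follows from~\cite{SC87}
and~\cite{CH96,OW98}. See also the summary in~\cite{Sim09}.

\begin{thm}[Local ergodic theorem]\label{thm:LET}
Consider a billiard in a compact domain with nondegenerate corners, bounded by finitely many
algebraic walls, each flat or a dispersing cylinder. Assume the \emph{Chernov--Sinai Ansatz}:
with respect to the volume on the set of states immediately after a singular collision,
almost every such state has a nonsingular, sufficient forward trajectory. Then:
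\begin{itemize}
\item[\emph{(a)}] The points whose trajectory has more than one singular collision lie in a
countable union of submanifolds of codimension at least two.
\item[\emph{(b)}] If the trajectory of a point has at most one singular collision and
contains a nonsingular sufficient segment, then a neighborhood of that point in its energy
surface lies, modulo a null set, in one ergodic component.
\item[\emph{(c)}] If almost every trajectory is sufficient, then the Lyapunov exponents
transverse to the flow are nonzero, and the flow is Bernoulli on each ergodic component.
\end{itemize}
\end{thm}

\noindent This is the only place where we need the walls to be algebraic.

\subsection{Analysis of collisions}\label{sct:collisions}

We now determine the neutral vectors.

\begin{lem}\label{lem:lines}
Consider a nonsingular segment on which every particle hits the piston and no $v_j^y$
vanishes. If $w$ is neutral, there are constants $\alpha_j,b_j$ such that
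\begin{equation}\label{eq:particle}
    w_j=\alpha_jv_j+b_je
\end{equation}
throughout the segment, and
\begin{equation}\label{eq:piston}
    w_0=\alpha_jV+b_j
\end{equation}
just before and just after each collision of particle $j$ with the piston. If particle $j$
hits an end, then $b_j=0$.
\end{lem}

\begin{proof}
Choose one collision of particle $j$ with the piston. There $w-\alpha_jv\in A$ for some
$\alpha_j$. By~\eqref{eq:kernel}, this gives~\eqref{eq:particle} and~\eqref{eq:piston} with
$b_j=w_0-\alpha_jV$. The reflection fixes $A$, so both relations hold on both sides of the
collision.

We follow~\eqref{eq:particle} forward and backward in time. It is unaffected by flights and by
collisions of other particles. It is preserved at the sides of the box, since those
reflections fix $e$. At any curved wall hit by particle $j$, we have $w-\beta v\in A$ for some
$\beta$. In both cases of~\eqref{eq:kernel} this implies $w_j^y=\beta v_j^y$, and so
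$\beta=\alpha_j$ because $v_j^y\neq0$. At an end, $w-\alpha_jv\in A$ now says that $b_j=0$. At
the piston, it says that~\eqref{eq:piston} holds. In either case $w-\alpha_jv$ is fixed by the
reflection, so the relations persist.
\end{proof}

\begin{lem}\label{lem:equal}
In the setting of Lemma~\ref{lem:lines}, suppose that every $b_j$ is zero and that $V$ never
vanishes. Then $w\in\R v$.
\end{lem}

\begin{proof}
The ratio $w_0/V$ is constant between collisions of the piston. By~\eqref{eq:piston}, it equals
$\alpha_j$ on both sides of a collision with particle $j$. Hence it is a constant $\alpha$,
every $\alpha_j$ equals $\alpha$, and $w=\alpha v$.
\end{proof}

The next lemma is the main point of the proof. It uses only the future of a trajectory, during
which some particles may never reach an end. Let $Z$ be the union of the hyperplanes
\[
    v_j^y=0,\qquad\quad \sigma MV+\sum_{j\in J}m_jv_j^x=0,
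\]
where $\sigma\in\{0,1\}$, $J\subset\{1,\dots,N\}$ and $(\sigma,J)\neq(0,\varnothing)$. In
particular, $Z$ contains the hyperplanes $V=0$ and $v_j^x=0$.

\begin{lem}\label{lem:half}
A nonsingular forward trajectory along which $v$ never lies in $Z$ is sufficient.
\end{lem}

\begin{proof}
Every particle hits the piston infinitely often. Otherwise its $(x,y)$ coordinates would
eventually follow a bounded billiard trajectory in an end of the box, and
Lemma~\ref{lem:end} in the appendix would give $v_j^x=0$.

Let $w$ be neutral on $[0,\infty)$, and apply Lemma~\ref{lem:lines}. By Lemma~\ref{lem:equal},
it suffices to show that every $b_j$ is zero. Suppose that $b=b_i\neq0$. Subtracting
$\alpha_iv$ from $w$, we may assume that $\alpha_i=0$. Set
\[
   J=\{j:\alpha_j=0,\ b_j=b\},\qquad p(t)=\sum_{j\in J}m_jv_j^x(t).
\]
A particle $j\in J$ never hits an end, so $v_j^x$ is monotone by~\eqref{eq:impulse}. Since
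$x_j$ is bounded, $v_j^x\to0$. Hence $p(t)\to0$ as $t\to\infty$.

If $J$ contains all the particles, the total axial momentum $MV+p$ is conserved. The center of
mass stays bounded, so $MV+p=0$ and $v\in Z$, a contradiction.

Otherwise, list the collisions of the piston in order. Call a maximal block of consecutive
collisions with particles of $J$ a \emph{run}. Since every particle hits the piston infinitely
often, there are infinitely many runs, each of them finite. Consider the time between a
collision with a particle of $J$ and an adjacent collision with a particle $k\notin J$. During
this time~\eqref{eq:piston} gives
\[
    b=w_0=\alpha_kV+b_k .
\]
Here $\alpha_k\neq0$, for otherwise $b_k=b$ and $k\in J$. Thus $V=(b-b_k)/\alpha_k$. So at the
beginning and at the end of every run but the first, $V$ belongs to a fixed finite set.

The momentum $MV+p$ is conserved during a run, and $p$ is constant between runs. Therefore the
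changes of $p$ over the runs take only finitely many values. They tend to zero because
$p(t)\to0$, so from some run onward they vanish. Between the later runs $p$ then has one
constant value, which must be its limit $0$. Again $v\in Z$, a contradiction.
\end{proof}

Combining Lemmas~\ref{lem:transverse} and~\ref{lem:half}, we obtain:

\begin{prop}\label{prop:outgoing}
Almost every point of an outgoing hypersurface has a nonsingular, sufficient forward
trajectory.
\end{prop}

\section{Proof of the main result for the box}\label{sct:proof}

Let $f$ be an invariant measurable function on an energy surface. Extend it to phase space so
that it does not depend on $\abs{v}$. We must show that $f$ is almost everywhere constant.

\paragraph*{Step 1: Verification of the Ansatz.}
By the proof of Lemma~\ref{lem:singular}, almost all of the states immediately after a singular
collision sweep out outgoing hypersurfaces in a short time. A set of such states of positive
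volume, taken at all speeds, sweeps out a set of positive measure in these hypersurfaces. So
Proposition~\ref{prop:outgoing} implies the Ansatz, and Theorem~\ref{thm:LET} applies.

Call a point \emph{good} if it satisfies the hypothesis of Theorem~\ref{thm:LET}(b). Then $f$ is
almost everywhere constant near each good point.

\paragraph*{Step 2: The points that are not good.}
Let $U$ be the open set of full measure on which $q$ is interior to $\mathcal{C}$, and $V$ and
all the $v_j^x$, $v_j^y$ are nonzero. We claim that the points of $U$ that are not good form a
negligible set. There are three cases.

First, suppose that the trajectory has a singular collision. By time reversal we may assume that
there is one in the past. By Lemma~\ref{lem:singular} and Proposition~\ref{prop:outgoing}, outside
a negligible set the forward trajectory is nonsingular and sufficient. By
Theorem~\ref{thm:LET}(a), outside another negligible set there is only one singular collision. The
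point is then good.

Second, suppose that the trajectory is nonsingular, and that $V$ and the $v_j^y$ never vanish on
it. If particle $j$ never hit the piston, or never hit an end, then $v_j^x$ would be monotone on
the whole time axis. As $v_j^x(0)\neq0$, the coordinate $x_j$ would be unbounded in one direction
of time. So every particle hits both the piston and an end. By Lemmas~\ref{lem:lines}
and~\ref{lem:equal}, the trajectory is sufficient, and the point is good.

Third, suppose that the trajectory is nonsingular, but that a coordinate
$G\in\{V,v_1^y,\dots,v_N^y\}$ vanishes at some time. By time reversal we may take this time to be
$-t<0$, with $t$ rational and no collision at $-t$. We may also assume that no two of these
coordinates ever vanish simultaneously, since that defines a set of codimension two. The point lies
on the hypersurface $\Phi^t\{G=0\}$. At time $-t$, a characteristic vector is $(a,0)$, where $a$ is
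the coordinate vector of $Q$ or of $y_j$.

Since $G\neq0$ at time $0$, the body to which $G$ belongs takes part in a collision with a curved
wall of $\mathcal{C}$ between the times $-t$ and $0$. Until the first such collision, $G$ remains
zero and $(a,0)$ changes only in sign. At that collision, $a\notin A+\R v$:
\begin{itemize}
\item If $G=v_j^y$, then $a-\beta v$ has a nonzero $y_j$ component for every $\beta$.
\item If $G=V$ and the piston hits particle $k$, then $a-\beta v\in A$ would give $\beta v_k^y=0$.
Thus $\beta=0$ and $a\in A$, which is false.
\end{itemize}
By~\eqref{eq:jump}, $\F$ becomes positive. So $\Phi^t\{G=0\}$ is outgoing near our point. Countably
many such pieces of hypersurfaces cover this case. By Proposition~\ref{prop:outgoing}, all but a
negligible set of their points have a sufficient future. This proves the claim.

In particular, almost every trajectory is sufficient.

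\paragraph*{Step 3: From local to global.}
The points of $U$ near which $f$ is not almost everywhere constant form a relatively closed,
negligible set $Y$. The orthogonal projection of $Y$ onto any hyperplane has measure zero. Hence,
inside a ball contained in $U$, any two open sets are joined by a line segment that avoids $Y$.
Along such a segment the local value of $f$ does not change. It follows that $f$ is almost
everywhere constant on each connected component of $U$.

\paragraph*{Step 4: Joining the components.}
The interior of $\mathcal{C}$ is connected, so the components of $U$ are labeled by the signs of
$V$, the $v_j^x$ and the $v_j^y$. If a nonsingular collision changes one pattern of signs into
another, then the flow carries an open subset of the first component into the second. The values of
$f$ on the two components then agree.

A collision with the side $y=0$ changes the sign of $v_j^y$ alone, so these signs do not matter. Let
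$G$ be $v_j^x$, or let $G$ be $V$ and $j$ be arbitrary, and prescribe the signs of the other axial
velocities. Place particle $j$ at a smooth point of its face where $\partial_yh_i\neq0$, with no other
contacts. Set $G=0$ and $v_j^z=0$, and choose $v_j^y$ so that the relative velocity is tangent to the
face. Then $v_j^y\neq0$, because exactly one of $V$ and $v_j^x$ is zero.

The impulse $c$ in~\eqref{eq:impulse} is a linear function of the velocities, with a nonzero
coefficient of $v_j^y$. So we can perturb $G$ and $v_j^y$ to make $c$ small and positive, while $G$
before the collision is $-1/2$ times its change in the collision. This collision reverses the sign of
$G$ and no other sign.

Thus $f$ has the same value on all components of $U$, and the flow is ergodic. The remaining assertions
of Theorem~\ref{thm:main} for the box follow from Theorem~\ref{thm:LET}(c). \qed

\begin{proof}[Proof of Corollary~\ref{cor:equilibrium}]
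Conditioned on the energy, $\nu$ has a density with respect to $\mu_E$. Mixing gives the stated limit on
each energy surface, and we integrate over $E$ by dominated convergence. The same argument applies to
$T_1$, $T_2$ and $MV^2$, which are bounded by a constant times $E$. The last assertion is Birkhoff's
Ergodic Theorem.
\end{proof}

\section{Generalization to planar containers with stops}\label{sct:general}

Now let the container be planar with stops. The stops and the back walls are additional flat walls of
$\mathcal{C}$. The corners are again nondegenerate, because the faces stay clear of the ends. The
material preceding Section~\ref{sct:collisions} therefore still applies, except that $v_j^x$ need not be
monotone during a visit to an end. There are two new phenomena. A particle may be trapped in an end, and
the piston may keep moving while no particle ever leaves the tube.

\subsection{Analysis of collisions}

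A collision with a back wall reverses $e$, and a collision with a stop replaces $(V,w_0)$ by
$(-V,-w_0)$. So the proof of Lemma~\ref{lem:lines} gives constants $\alpha_j$ and $b_j\geq0$ with
\begin{equation}\label{eq:signed}
    w_j=\alpha_jv_j\pm b_je,\qquad w_0=\alpha_jV\pm b_j .
\end{equation}
The second relation holds at the collisions of particle $j$ with the piston, with the same sign as the
first. The sign changes only when particle $j$ hits a back wall, and $b_j=0$ if the particle hits a curved
fixed wall. Lemma~\ref{lem:equal} is unchanged, since the stops preserve $w_0/V$.

Set $\lambda=Q_+-Q_-$. Consider the nonzero linear forms
\[
  \Lambda(v)=\sigma_0MV+\sum_j\sigma_jm_jv_j^x,\qquad \sigma_0,\dots,\sigma_N\in\{-1,0,1\}.
\]
Let $Z'$ be the union of the sets $\{v_j^y=0\}$, the sets $\{\Lambda=0\}$, and the sets
\begin{equation}\label{eq:resonance}
  \Bigl(M+\frac{\ell^2}{\lambda^2}\sum_jm_jr_j^2\Bigr)\Lambda(v)^2=M^2\ip{v}{v},
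  \qquad r_1,\dots,r_N\in\mathbb{Q}.
\end{equation}
These are countably many proper algebraic sets.

\begin{lem}\label{lem:half2}
Suppose that along a nonsingular forward trajectory, every particle hits the piston infinitely often and
$v$ never lies in $Z'$. Then the trajectory is sufficient.
\end{lem}

\begin{proof}
As before, suppose that $w$ is neutral, that $b=b_i>0$ and that $\alpha_i=0$. Let
$J=\{j:\alpha_j=0,\ b_j=b\}$. We only consider times after every particle has hit the piston. A particle
$j\in J$ never hits a curved fixed wall. By part (i) of the Main Assumption, it cannot hit a back wall
either. So $w_j=\sigma_jbe$ with a constant sign $\sigma_j$, and $v_j^x$ tends monotonically to zero. Set
\[
   p=\sum_{j\in J}\sigma_jm_jv_j^x,\qquad u=MVw_0/b .
\]
At a collision of the piston with $j\in J$, we have $u=\sigma_jMV$ on both sides, so $p+u$ is conserved. At
a stop, $p$ and $u$ do not change.

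Suppose first that $J$ does not contain all the particles, and define runs as before, ignoring the stops.
Between a run and an adjacent collision with $k\notin J$, the pair $(V,w_0)$ changes at most in sign. There
$\abs{w_0}=b$, and~\eqref{eq:signed} holds for $k$. As before, $\alpha_k\neq0$, and so $u$ belongs to a fixed
finite set. The changes of $p$ over the runs again take finitely many values and tend to zero. Hence $p=0$
between the later runs, and $v\in Z'$, a contradiction.

Now suppose that $J$ contains all the particles. Then $u=\pm MV$, and $p+u$ is a constant $C$. At each time
$C=\Lambda(v)$ for one of the forms above, so $C\neq0$. Since $p\to0$, we have $\abs{V}\to\abs{C}/M$.

Unfold $Q$ at the stops and each $y_j$ at the sides of the strip. They become coordinates on circles of lengths
$2\lambda$ and $2\ell$. The impulses in~\eqref{eq:impulse} are summable, because each $v_j^x$ is monotone and
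bounded. So the unfolded velocities converge to limits $V_\infty$ and $s_j$, with $M\abs{V_\infty}=\abs{C}$.

We claim that $s_j/\ell$ is a rational multiple of $V_\infty/\lambda$. Say that $j$ is a left particle. Then
$v_j^x$ decreases to zero through infinitely many collisions, so $x_j$ is strictly increasing. Fix a time $t_1$
later than one of these collisions. The open set
\[
   O=\{(Q,y):Q-h_1(y)<x_j(t_1)\}
\]
contains the point where that collision occurred, but $(Q(t),y_j(t))\notin O$ for $t\geq t_1$. If the claim were
false, the linear flow on the unfolded torus with velocity $(V_\infty,s_j)$ would be minimal. All of its orbit
segments of some fixed duration would then meet a fixed compact subset of the lift of $O$. On late intervals of
that duration, the true motion is uniformly close to this linear flow. So the true motion would enter $O$, which
is impossible.

Thus $s_j=r_j\ell V_\infty/\lambda$ with $r_j\in\mathbb{Q}$. Letting $t\to\infty$ in the conserved energy gives
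\[
   \ip{v}{v}=V_\infty^2\Bigl(M+\frac{\ell^2}{\lambda^2}\sum_jm_jr_j^2\Bigr).
\]
Since $\Lambda(v)^2=C^2=M^2V_\infty^2$, this is~\eqref{eq:resonance}. So $v\in Z'$, a contradiction.
\end{proof}

\subsection{Trapped particles}

To recover Proposition~\ref{prop:outgoing} from Lemmas~\ref{lem:transverse} and~\ref{lem:half2}, we need one more
fact.

\begin{lem}
On an outgoing hypersurface $H$, almost every forward trajectory contains infinitely many collisions of each
particle with the piston.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:transverse}, we may restrict attention to nonsingular trajectories with $v_j^y\neq0$. Forward
images of $H$ are outgoing, and we may take countable unions over rational times and over small pieces. So it
suffices to show that on a small connected piece of $H$, almost every point has at least one future collision of
particle $j$ with the piston.

Let $\pi$ assign to a state the oriented line along which particle $j$ is moving. This is a submersion onto a
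two-dimensional space. Let $\mathcal{B}$ be the set of those lines whose forward trajectory in $\mathcal{T}_i$,
continued from the current flight, does not escape. If particle $j$ never hits the piston, its line is in
$\mathcal{B}$. The space of lines is locally foliated by diverging fronts, so $\mathcal{B}$ is null by part (ii) of
the Main Assumption.

By analyticity, $\pi|_H$ has rank two almost everywhere or rank one everywhere. In the first case,
$H\cap\pi^{-1}\mathcal{B}$ is null. In the second case, $H$ is locally of the form $\{G\circ\pi=0\}$ for a curve
$\gamma=\{G=0\}$. The characteristic vector of $H$ then involves only particle $j$. Both of its components are
orthogonal to $v_j$, because $G\circ\pi$ is unchanged by moving the particle along its line or by changing its
speed. It projects to a nonzero tangent vector of $\gamma$. Since $\F>0$ on it, $\gamma$ is a diverging front.
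Thus $\gamma\cap\mathcal{B}$ is null in $\gamma$, and $H\cap\pi^{-1}\mathcal{B}$ is null in $H$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

Step 1 is unchanged. Call a state of a particle \emph{escaping} if its trajectory in $\mathcal{T}_i$, followed either
forward or backward, makes finitely many nonsingular collisions and is then in the tube, moving away from its end. This
is an open condition of full measure. Redefine $U$ as the set of interior points at which $V$ and all the $v_j^y$ are
nonzero and every particle is escaping.

In Step 2, only the second case needs a new argument. Every particle hits the piston, since otherwise it would escape to
infinity. Suppose that particle $j$ never hits a curved fixed wall. By part (i) of the Main Assumption it never hits a
back wall, so $v_j^x$ is monotone on the whole time axis. It is not identically zero, so $x_j$ is unbounded, which is
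impossible. Hence every $b_j$ is zero, and the trajectory is sufficient.

Step 3 is unchanged. Step 4 shows that $f$ has a single value on the subset $U_0\subset U$ where all the particles are in
the tube and all the $v_j^x$ are nonzero.

It remains to connect almost every point of $U$ to $U_0$. For almost every point, the forward trajectory of each particle
in its region $\mathcal{T}_i$ is nonsingular, escapes, and has $v^x$ and $v^y$ nonzero on every flight. Take a particle
that is not in the tube. Slide it along this trajectory until it has just entered the tube, keeping all the other
coordinates fixed. The piston is not in the way. Between reflections this is a path in $U$, so the value of $f$ does not
change. At a reflection, the flow carries interior states near the incoming state to interior states near the outgoing
one, so again the value of $f$ does not change. After doing this for each particle we arrive in $U_0$. Thus $f$ is almost
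everywhere constant, and Theorem~\ref{thm:LET}(c) finishes the proof. \qed

\appendix

\section{Trajectories in an end of the box}\label{sct:ends}

\begin{lem}\label{lem:end}
Let $g$ be a bulge on $[0,\ell]$. If a nonsingular forward billiard trajectory in
$\{0\leq y\leq\ell,\ x\geq g(y)\}$ is bounded, then $v^x=0$ from some time on.
\end{lem}

\begin{proof}
We may assume that the speed is $1$. At a collision with the end at a point of slope $s=g'(y)$, the component $v^x$
increases by
\[
    \frac{2(sv^y-v^x)}{1+s^2}>0,
\]
and it does not change at other times. Since $x$ is bounded, $v^x\leq0$ and $v^x\to0$. If there are finitely many
collisions with the end, we are done.

Otherwise $v^x<0$ at all times, so $x$ strictly decreases to a limit $x_\infty$. The increments of $v^x$ tend to zero and
$\abs{v^y}\to1$, so the slopes at the collision points tend to zero. Choose a subsequence of collisions that lie on one
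smooth arc $x=\tilde g(y)$ and occur at points $y_k\to y_*$. Then $\tilde g'(y_*)=0$, so $y_*$ maximizes the concave
function $\tilde g$. Therefore
\[
    x_\infty<\tilde g(y_k)\leq\tilde g(y_*)=x_\infty ,
\]
a contradiction.
\end{proof}

On a diverging front, only countably many trajectories are singular or ever have $v^x=0$. This is the transversality
argument of Lemma~\ref{lem:transverse}, applied in the plane. So the ends of the box satisfy part (ii) of the Main
Assumption. Part (i) is vacuous, as there is no back wall.

\begin{thebibliography}{BCST02}

\bibitem[BCST02]{BCST02} P.~B\'alint, N.~Chernov, D.~Sz\'asz and I.~P.~T\'oth.
Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem.
\emph{Ann. Henri Poincar\'e} 3 (2002), 451--482.

\bibitem[BFK98]{BFK98} D.~Burago, S.~Ferleger and A.~Kononenko.
Uniform estimates on the number of collisions in semi-dispersing billiards.
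\emph{Ann. of Math.} 147 (1998), 695--708.

\bibitem[BLPS92]{BLPS92} L.~Bunimovich, C.~Liverani, A.~Pellegrinotti and Yu.~Suhov.
Ergodic systems of $n$ balls in a billiard table.
\emph{Comm. Math. Phys.} 146 (1992), 357--396.

\bibitem[Ca63]{Ca63} H.~B.~Callen. \emph{Thermodynamics}. Wiley, New York, 1963.

\bibitem[CH96]{CH96} N.~Chernov and C.~Haskell.
Nonuniformly hyperbolic K-systems are Bernoulli.
\emph{Ergodic Theory Dynam. Systems} 16 (1996), 19--44.

\bibitem[CL02]{CL02} N.~Chernov and J.~L.~Lebowitz.
Dynamics of a massive piston in an ideal gas: oscillatory motion and approach to equilibrium.
\emph{J. Stat. Phys.} 109 (2002), 507--527.

\bibitem[CLS02]{CLS02} N.~Chernov, J.~L.~Lebowitz and Ya.~Sinai.
Dynamics of a massive piston in an ideal gas.
\emph{Russian Math. Surveys} 57 (2002), 1045--1125.

\bibitem[CM06]{CM06} N.~Chernov and R.~Markarian.
\emph{Chaotic Billiards}. American Mathematical Society, 2006.

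\bibitem[CS07]{CS07} N.~Chernov and N.~Sim\'anyi.
Flow-invariant hypersurfaces in semi-dispersing billiards.
\emph{Ann. Henri Poincar\'e} 8 (2007), 475--483.

\bibitem[GPL03]{GPL03} Ch.~Gruber, S.~Pache and A.~Lesne.
Two-time-scale relaxation towards thermal equilibrium of the enigmatic piston.
\emph{J. Stat. Phys.} 112 (2003), 1177--1206.

\bibitem[KSS90]{KSS90} A.~Kr\'amli, N.~Sim\'anyi and D.~Sz\'asz.
A ``transversal'' fundamental theorem for semi-dispersing billiards.
\emph{Comm. Math. Phys.} 129 (1990), 535--560.

\bibitem[LW95]{LW95} C.~Liverani and M.~Wojtkowski.
Ergodicity in Hamiltonian systems.
\emph{Dynamics Reported (N.S.)} 4 (1995), 130--202.

\bibitem[NS04]{NS04} A.~I.~Neishtadt and Ya.~G.~Sinai.
Adiabatic piston as a dynamical system.
\emph{J. Stat. Phys.} 116 (2004), 815--820.

\bibitem[OAI26]{OAI26} OpenAI.
Ergodicity of triangular billiards with an irrational angle.
Preprint, September 2026, \texttt{github.com/openai/math}.

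\bibitem[OW98]{OW98} D.~Ornstein and B.~Weiss.
On the Bernoulli nature of systems with some hyperbolic structure.
\emph{Ergodic Theory Dynam. Systems} 18 (1998), 441--456.

\bibitem[SC87]{SC87} Ya.~G.~Sinai and N.~Chernov.
Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls.
\emph{Russian Math. Surveys} 42 (1987), 181--207.

\bibitem[Sim99]{Sim99} N.~Sim\'anyi.
Ergodicity of hard spheres in a box.
\emph{Ergodic Theory Dynam. Systems} 19 (1999), 741--766.

\bibitem[Sim09]{Sim09} N.~Sim\'anyi.
Conditional proof of the Boltzmann--Sinai ergodic hypothesis.
\emph{Invent. Math.} 177 (2009), 381--413.

\bibitem[Sim13]{Sim13} N.~Sim\'anyi.
Singularities and non-hyperbolic manifolds do not coincide.
\emph{Nonlinearity} 26 (2013), 1703--1717.

\bibitem[SS00]{SS00} N.~Sim\'anyi and D.~Sz\'asz.
Non-integrability of cylindric billiards and transitive Lie group actions.
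\emph{Ergodic Theory Dynam. Systems} 20 (2000), 593--610.

\bibitem[Wri07]{Wri07} P.~Wright.
The periodic oscillation of an adiabatic piston in two or three dimensions.
\emph{Comm. Math. Phys.} 275 (2007), 553--580.

\end{thebibliography}

\end{document}
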